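# The sharp $L^q$ range for projections of self-similar measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every self-similar measure on $\mathbb R^d$ we prove a formula for the worst-case $L^q$ dimension of its $k$-dimensional projections. The rotations need not commute, and no separation is assumed. When the rotations have a spectral gap of any size and the dimension exceeds $k$, this determines exactly the $q<\infty$ for which all projections have $L^q$ densities. For example, for free algebraic rotations in $\mathbb R^3$, this happens if and only if $\dim_q\nu>k$. We also strengthen the explicit Besov criterion of Algom, Rodriguez Hertz and Wang in its full generality.

## 1. Introduction

Let $f_i(x)=r_iO_ix+t_i$ be finitely many similarities of $\mathbb R^d$, with $0<r_i<1$ and $O_i\in O(d)$. Let $\nu=\sum p_if_i\nu$ be a self-similar measure with all $p_i>0$. After rescaling, each $f_i$ maps the closed unit ball $B$ into itself. For a word $u$, write $f_u,r_u,O_u,p_u$ for the corresponding products. Let $\mathcal W_n$ be the set of minimal words with $r_u\le2^{-n}$, equipped with the probability $\mathsf p(u)=p_u$.

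Logarithms are to base 2, $q'=q/(q-1)$, and $\mathcal D_n$ denotes the dyadic cubes of side $2^{-n}$. For $1<q<\infty$ put
$$R_n(\mu)=\frac1{1-q}\log\sum_{Q\in\mathcal D_n}\mu(Q)^q,\qquad \dim_q\mu=\liminf_n\frac{R_n(\mu)}n .$$
We identify a subspace $V\in G_{d,k}$ with the matrix of its orthogonal projection $\pi_V$.

Let $G$ be the closed group generated by the $O_i$. Let $\mathcal O$ be a $G$-orbit in $G_{d,k}$, or all of $G_{d,k}$. Let $\varrho$ be the spectral radius of
$$P\phi(W)=\sum_i p_i\phi(O_i^{-1}W)$$
on the mean-zero space $L^2_0(\mathcal O)$. Put
$$\Lambda(\mathcal O)=\frac{\log\varrho}{\log\min_i r_i},\qquad \Lambda_k=\Lambda(G_{d,k}).$$

### Previous results

Let $\mathcal O=GV$ have dimension $\ell$, and let $\psi_m$ be radial Littlewood–Paley kernels at frequency $2^m$. Algom, Rodriguez Hertz and Wang [ARW, Theorem 1.9] take $1<q\le2$ and $k<s<S$, with $S$ below an orbit-relative $L^q$ dimension, so that
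$$\sum_m2^{m(q-1)(S-k)}\int_{\mathcal O}\|\pi_W\nu*\psi_m\|_q^q\,dW<\infty. \tag{1}$$
If $q<2$, they also assume $\ell<2q$. They prove that $\pi_V\nu\in B^{(s-k)/q'}_{q,q}$ provided
$$\Lambda_0>s(q-1)+\frac{s\,(\ell/2+s(q-1))}{S-s}. \tag{2}$$
Here $\Lambda_0\le\Lambda(\mathcal O)$ is defined using an average of operator norms in place of $\varrho$. This requires a large spectral gap, and the requirement blows up as the dimension decreases to $k$.

Jin and Sahlsten [JS] then proved that, for $d\ge3$, dense rotations and finite $t$-energy for some $t>k$ make every projection absolutely continuous. No spectral gap is needed. Their densities lie in $L(\log L)^a$ for all $a$, but they obtain no $L^q$ bound. See [JS2, ARW2] for planar and nonlinear counterparts. Kittle and Kogler [KK] showed that an absolutely continuous self-similar measure lies in $L^q$ for some $q>1$.

Sharp results on the $L^q$ dimensions of all projections are known for maps with a common linear part [Sh, CS]. Shmerkin and Usuki [SU] recently treated non-homogeneous systems with commuting Diophantine rotations. To my knowledge, no such result was known for rotations dense in $SO(d)$, $d\geq3$.

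### New results

Following the worst-case viewpoint of [SU], define
$$\tau_k(q)=\liminf_n\frac1n\inf_{V\in G_{d,k}}R_n(\pi_V\nu).$$
Thus $\tau_k(q)\le\dim_q\pi_V\nu\le\min(k,\dim_q\nu)$ for every $V$, and $\tau_d(q)=\dim_q\nu$. To count coincidences between words at arbitrarily fine exponential scales, put
$$Z_k(n,m)=\sup_{V\in G_{d,k}}\sum_{Q'\in\mathcal D_m}\ \sup_{y\in B}\sum_{Q\in\mathcal D_m}\mathsf p\{u\in\mathcal W_n:\ O_u^{-1}V\in Q',\ \pi_Vf_u(y)\in Q\}^q,$$
$$\kappa_k(q)=\sup_{C\in\mathbb N}\ \liminf_n\frac{\log Z_k(n,Cn)}{(1-q)n}.$$
Note that $\kappa_0=0$. Our first theorem says that these coincidences account for all loss of $L^q$ dimension.

**Theorem 1.** For every self-similar measure, every $1<q<\infty$ and every $0\le k\le d$,
$$\tau_k(q)=\min_{0\le j\le d}\big(\kappa_j(q)+\max(k-j,0)\big).$$

**Theorem 2.** Let $1\le k<d$, and suppose that $\Lambda_k>0$ and $\dim\nu>k$. Put
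$$q_*=\sup\{q>1:\ \kappa_j(q)\ge\min(j,k)\text{ for all }1\le j\le d\}.$$
Then $q_*\in(1,\infty]$, and the following hold.

1. If $1<q<q_*$, then $\sup_{V\in G_{d,k}}\|\pi_V\nu\|_{B^\varepsilon_{q,q}}<\infty$ for some $\varepsilon>0$. In particular, all projections have $L^q$ densities.
2. If $q_*\le q<\infty$, then $\pi_V\nu\notin L^q$ for a dense $G_\delta$ set of $V$.

The exponents $\kappa_j$ are not explicit in general, but they can be estimated from the rotations alone.

**Corollary 3.** Let $1\le k<d$. If $\dim_q\nu>k$ and $\Lambda_k>k/\min(2,q')$, then all $k$-dimensional projections lie in $B^\varepsilon_{q,q}$ for some $\varepsilon>0$. For $d\ge3$ and $q\ge2$, the threshold $k/q'$ cannot be lowered.

For $L^2$ densities, (2) requires $\Lambda_0>k(D+\ell/2)/(D-k)$, where $D=\dim_2\nu$. Corollary 3 replaces this by the optimal condition $\Lambda_k>k/2$. In the next case no numerical condition on the gap remains.

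**Corollary 4.** Let $d=3$ and $k\in\{1,2\}$. Suppose there are at least two maps, the $O_i\in SO(3)$ have algebraic entries, and $O_u\ne O_v$ for distinct words $u,v$. The ratios, translations and weights are arbitrary.

1. We have $\dim_q\pi_V\nu=\min(k,\dim_q\nu)$ for all $V\in G_{3,k}$ and $1<q<\infty$.
2. If $\dim\nu>k$, then all $\pi_V\nu$ lie in $L^q$ if and only if $\dim_q\nu>k$.
3. Under the open set condition, every slice of the attractor $K$ by an affine subspace of codimension $k$ has upper box dimension at most $\max(\dim K-k,0)$.

For example, the rotations by $\arccos(-3/5)$ about the three coordinate axes generate a free group [LPS]. Use them with equal weights, a common ratio $r>1/3$ and strong separation. Then every line projection lies in $L^q$ for every $q<\infty$, however close $\dim\nu$ is to 1.

Finally, the following contains [ARW, Theorem 1.9], including its explicit exponent and arbitrary orbits.

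**Theorem 5.** Let $1<q<\infty$ and $k<s<S$. Assume (1) for an orbit $\mathcal O$ of any dimension $\ell$. If
$$\Lambda(\mathcal O)>\frac{s(q-1)}2+\frac{s\ell}{2(S-s)},$$
then $\pi_V\nu\in B^{(s-k)/q'}_{q,q}$ for every $V\in\mathcal O$.

### Method

The main work is Theorem 1. Without commutativity there is no convolution structure. We write $R_n$ as a minimum, over all laws on the symbolic space, of entropy plus $q'$ times relative entropy. Since $q'>1$, minimizers have approximate independence properties, and these replace the convolution structure.

The only deep input to Theorem 1 is Hochman's inverse theorem [Ho]. Lemma 7 is an entropy analogue of the flattening theorems of [Sh, CS], and the comparison with rank $k-1$ follows [CS]. Detecting an affine map by evaluating it at several points comes from [Ho, BHR]; see [Us] for linearization in an $L^q$ setting. Here the points are drawn from a single fibre, and a comparison with rank $k+1$ shows that they span it. Theorem 2 also uses the $L^1$ idea of [JS, ARW2]. Its endpoint is a self-improvement statement analogous to [KK].

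## 2. An entropy formulation

Fix $q$. Implicit constants may depend on the system and on $q$, but never on a subspace or a law.

For a random vector or matrix $Y$, let $[Y]_a$ be its cube in $\mathcal D_a$, and put $H_a(Y|\xi)=H([Y]_a|\xi)$. Mutual information is denoted by $I$. We say that $\xi$ *locates $Y$ at level $a$* if, given $\xi$, the variable $Y$ lies in a ball of radius $O(2^{-a})$. Then $H_a(Y|\xi)=O(1)$. Perturbations of size $O(2^{-a})$ change $H_a$ by $O(1)$, and so do known similarities with ratio comparable to 1.

Let $\omega$ be a random infinite word with an **arbitrary** law, and let $x\in B$ be the point it codes. Let $u_i\in\mathcal W_i$ be its prefix, $\omega^i$ the remaining tail, and $x^i$ the point coded by $\omega^i$. Thus $x=f_{u_i}(x^i)$. For $i\le j$, write $u_j=u_iw_{ij}$.

For a finite-valued random variable $\xi$, put
$$D_n(\omega|\xi)=-\mathbb E\log p_{u_n}-H(u_n|\xi),$$
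and write $D_n$ for the unconditional version. This is a relative entropy with respect to $\mathsf p$, and
$$D_n(\omega|\xi,\xi')=D_n(\omega|\xi)+I(u_n;\xi'|\xi). \tag{3}$$
The word $w_{ij}$ and the $\mathcal W_{j-i}$-prefix of $\omega^i$ differ by boundedly many letters. Hence
$$D_j(\omega|\xi)-D_i(\omega|\xi)=D_{j-i}(\omega^i|u_i,\xi)+O(1). \tag{4}$$

**Lemma 6.** (a) For any function $\phi$ on $\mathcal W_n$,
$$\min_{\text{laws of }\omega}\big(q'D_n+H(\phi(u_n))\big)=\frac1{1-q}\log\sum_y\mathsf p(\phi=y)^q.$$
(b) If the subspace $U\in G_{d,l}$ is a function of $\xi$, then, uniformly,
$$q'\big(D_j(\omega|\xi)-D_i(\omega|\xi)\big)+H_j(\pi_Ux|u_i,\xi)\ge\tau_l\,(j-i)-o(j-i).$$

*Proof.* (a) Let $\mu=\phi\mathsf p$, and let $\mu'$ be the law of $\phi(u_n)$. Then $D_n\ge D(\mu'\|\mu)$, with equality when the density of $u_n$ with respect to $\mathsf p$ is a function of $\phi$. Moreover,
$$q'D(\mu'\|\mu)+H(\mu')=\frac1{q-1}\sum_y\mu'(y)\log\frac{\mu'(y)}{\mu(y)^q}.$$
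By Jensen's inequality this is minimized when $\mu'\propto\mu^q$, which gives the stated value.

(b) Taking $\phi(u)=[\pi_Uf_u(0)]_n$ in (a) gives
$$\inf_{\text{laws}}\big(q'D_n+H_n(\pi_Ux)\big)=R_n(\pi_U\nu)+O(1). \tag{5}$$
Apply this with $n=j-i$ to the law of $\omega^i$ given $(u_i,\xi)$ and the subspace $O_{u_i}^{-1}U$. Then use (4). ∎

Given $V\in G_{d,k}$, we write
$$X=\pi_Vx,\qquad V_i=O_{u_i}^{-1}V,\qquad \Phi_i=q'D_i+H_i(X).$$

## 3. Entropy growth

We use [Ho, Theorem 2.8] in the following form.

**Inverse theorem.** Along a sequence $L\to\infty$, let $X,Y$ be independent, uniformly bounded random vectors in $\mathbb R^k$ with $H_L(X+Y)\le H_L(X)+o(L)$. Fix $m$. For large $L$ there are subspaces $U_i\le\mathbb R^k$ such that, for all but a proportion $2^{-m}$ of the indices $0\le i\le L$,
$$H_{i+m}(X|[X]_i)\ge H_{i+m}(\pi_{U_i^\perp}X|[X]_i)+m\dim U_i-O(1),$$
$$H_{i+m}(Y|[Y]_i)\le m\dim U_i+O(1).$$

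To obtain this form, take $\varepsilon=4^{-m}$ in Hochman's statement, apply Markov's inequality in $i$, and average his saturation and concentration conclusions over components.

**Lemma 7.** Suppose $\tau_k<\tau_{k-1}+1$. For all $R_0,\sigma>0$ there is $\varepsilon>0$ with the following property. Uniformly over $V\in G_{d,k}$ and all joint laws of $\omega$ and a finite-valued $Y\in V$ with $|Y|\le R_0$,
$$q'D_L(\omega|Y)+H_L(X+Y)\ge\tau_kL+\varepsilon\big(H_L(Y)-\sigma L\big)-o(L). \tag{6}$$

*Proof.* Identify $V$ with $\mathbb R^k$, and put $I_L=I(Y;u_L)$. Since $u_L$ locates $X$ at level $L$,
$$H_L(X+Y)\ge H_L(X|Y)-O(1)\ge H_L(X)-I_L-O(1).$$
By (3), the left side of (6) is therefore at least
$$\Phi_L+(q'-1)I_L-O(1)\ge\tau_kL-o(L).$$
Also $H_L(Y)\le kL+O(1)$. So it suffices to rule out a sequence $L\to\infty$ along which $H_L(Y)\ge\sigma L$ and the left side of (6) is $\tau_kL+o(L)$. Along such a sequence,
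$$\Phi_L=\tau_kL+o(L),\qquad I_L=o(L). \tag{7}$$

*Independent case.* Suppose $Y$ is independent of $\omega$. By (7), the inverse theorem applies. Put $\gamma=\tau_{k-1}+1-\tau_k>0$. The elementary inequality $\tau_j\le\tau_{j-1}+1$ gives
$$\tau_{k-l}+l\ge\tau_k+\gamma l/k\qquad(0\le l\le k).$$
Let $i$ be a non-exceptional index, and let $l=\dim U_i$. Since $u_i$ locates $X$ at level $i$, Lemma 6(b) gives
$$\begin{aligned}\Phi_{i+m}-\Phi_i&\ge q'(D_{i+m}-D_i)+H_{i+m}(\pi_{U_i^\perp}X|u_i)+lm-O(1)\\&\ge(\tau_{k-l}+l)m-o(m)\\&\ge\tau_km+\tfrac\gamma k\big(H_{i+m}(Y)-H_i(Y)\big)-o(m).\end{aligned}$$
For exceptional $i$, the resulting bound holds with error $O(m)$. Sum over $0\le i\le L-m$ and divide by $mL$. Letting $L\to\infty$ and then $m\to\infty$ gives $\liminf\Phi_L/L\ge\tau_k+\gamma\sigma/k$. This contradicts (7), so (6) holds for independent pairs.

*General case.* Fix $m$. For multiples $i$ of $m$ with $i+m\le L$, put $\xi_i=([Y]_i,u_i)$. The chain rule gives
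$$\sum_iI(Y;u_{i+m}|\xi_i)\le\sum_iI(Y;u_{i+m}|u_i)\le I_L=o(L).$$
Given $\xi_i$, let $Y_i$ be a copy of $Y$ independent of $\omega$. By Pinsker's inequality, the total variation distance between the laws of $(\xi_i,Y,u_{i+m})$ and $(\xi_i,Y_i,u_{i+m})$ tends to zero on average over $i$.

At level $i+m$ we may replace $X$ by $\pi_Vf_{u_{i+m}}(0)$. Given $\xi_i$, the sums $X+Y$ and $X+Y_i$ meet only $2^{O(m)}$ cubes of that level. Continuity of entropy therefore gives
$$\begin{aligned}\sum_iH_{i+m}(X+Y_i|\xi_i)&\le\sum_iH_{i+m}(X+Y|\xi_i)+O(L/m)+o(L)\\&\le H_L(X+Y)+O(L/m)+o(L).\end{aligned}$$
The second step holds because $\xi_i$ locates $X+Y$ at level $i$. We also have
$$\sum_iD_m(\omega^i|\xi_i)\le D_L(\omega|Y)+O(L/m)$$
by (3) and (4), and
$$\sum_iH_{i+m}(Y|\xi_i)\ge H_L(Y|u_L)-O(m)\ge\sigma L-o(L).$$

Condition on $\xi_i$, translate, and rescale by $(r_{u_i}O_{u_i})^{-1}$. The independent case, applied in $V_i$ with $\sigma/2$, gives
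$$q'D_m(\omega^i|\xi_i)+H_{i+m}(X+Y_i|\xi_i)\ge\tau_km+\varepsilon'\big(H_{i+m}(Y|\xi_i)-\sigma m/2\big)-o(m),$$
where $\varepsilon'>0$ does not depend on $m$. Sum over $i$, with $m$ large. The left side of (6) is then at least $(\tau_k+\varepsilon'\sigma/4)L-o(L)$, a contradiction. ∎

## 4. Proof of Theorem 1

Set $\tau_{d+1}=\infty$. The main step is to prove that, for $1\le k\le d$,
$$\tau_k<\min(\tau_{k-1}+1,\ \tau_{k+1})\quad\Longrightarrow\quad\tau_k\ge\kappa_k. \tag{8}$$
We assume the hypothesis of (8) in §§4.1–4.4.

### 4.1. Extremal laws

Consider a sequence of integers $N\to\infty$, each with a subspace $V\in G_{d,k}$ and a law of $\omega$. Call it *extremal* if $\Phi_N\le\tau_kN+o(N)$. Extremal sequences exist by (5).

Conditioning on events $E$ of probability bounded below preserves extremality. Indeed, by (3), conditioning on the indicator of $E$ increases the average value of $\Phi_N$ by at most $q'$. On the other hand, both conditional values are at least $\tau_kN-o(N)$.

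Put
$$T=[X]_N,\qquad b_i=\pi_Vf_{u_i}(0),\qquad A_i=2^ir_{u_i}\pi_VO_{u_i},$$
so that $X=b_i+2^{-i}A_ix^i$.

**Lemma 8.** For an extremal sequence, the following hold uniformly in $0\le i\le j\le N$, with $a=j-i$:

(a) $\Phi_j-\Phi_i=\tau_ka+o(N)$.

(b) $I(u_i;[X]_j\mid[X]_i)=o(N)$.

(c) $I(u_i;w_{ij}\mid[V_i]_a)=o(N)$.

(d) $H_j(b_i\mid[b_i]_i,[A_i]_a)=o(N)$.

*Proof.* Denote the informations in (b) and (c) by $I_b$ and $I_c$. Since $u_i$ locates $X$ at level $i$,
$$\Phi_j-\Phi_i=q'(D_j-D_i)+H_j(X|u_i)+I_b+O(1)\ge\tau_ka+I_b-o(N). \tag{9}$$
Apply this to $[0,i]$, $[i,j]$ and $[j,N]$, and compare the sum with $\Phi_N$. This proves (a) and (b).

For (c), put $\zeta=[V_i]_a$, and choose a subspace $W=W(\zeta)\in G_{d,k}$ in that cube. Then
$$D_j-D_i=D_a(\omega^i|\zeta)+I_c+O(1).$$
Since $w_{ij}$ locates $x^i$ at level $a$, also
$$H_j(X|u_i)=H_a(\pi_Wx^i|u_i)+O(1)\ge H_a(\pi_Wx^i|\zeta)-I_c-O(1).$$
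Insert these into (9), and apply Lemma 6(b) to $\omega^i$. We get $\Phi_j-\Phi_i\ge\tau_ka+(q'-1)I_c-o(N)$, which proves (c).

For (d), put $\xi=([b_i]_i,[A_i]_a)$. It locates $X$ at level $i$, and $(\xi,b_i)$ is a function of $u_i$. Hence
$$\Phi_j-\Phi_i\ge q'D_a(\omega^i|\xi,b_i)+H_j(X|\xi)-O(1).$$
Given $\xi$, fix a possible value $\tilde b$ of $b_i$ and a possible value $cO\pi_W$ of $A_i$. Here $c\asymp1$, $O$ is orthogonal and $OW=V$. Then
$$2^ic^{-1}O^{-1}(X-\tilde b)=Y+\pi_Wx^i+O(2^{-a}),$$
where $Y=2^ic^{-1}O^{-1}(b_i-\tilde b)\in W$ is bounded. Lemma 7 gives
$$\Phi_j-\Phi_i\ge\tau_ka+\varepsilon\big(H_j(b_i|\xi)-\sigma a\big)-o(N).$$
By (a), $H_j(b_i|\xi)\le\sigma N+o(N)$ for every $\sigma>0$. ∎

### 4.2. The fibres do not concentrate near hyperplanes

**Lemma 9.** Consider an extremal sequence, and integers $n,h$ with $n+h\le N$ and $h\asymp N$. Let the unit vector $e\in V_n^\perp$ and the number $c$ be functions of $(u_n,T)$. Then
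$$\mathbb P\big(|e\cdot x^n-c|\le2^{-h}\big)\to0.$$

*Proof.* Suppose not. After passing to a subsequence and conditioning, we obtain an extremal sequence for which the event holds almost surely. Put $e'=O_{u_n}e\in V^\perp$. Then $(u_n,T)$ locates $e'\cdot x$ at level $n+h$.

Fix a large integer $M$, and let $l=\lfloor h/M\rfloor$. Round $e'$ to a point $\tilde e$ of a $2^{-l}$-net of the unit sphere of $V^\perp$, so that $H(\tilde e)=O(l)$.

Let $i=n+sl$ and $j=i+l$, where $0\le s<M$. We have
$$\tilde e\cdot x=e'\cdot x+(\tilde e-e')\cdot f_{u_i}(0)+O(2^{-j}).$$
So $(u_i,T)$ locates $\tilde e\cdot x$ at level $j$, and so does $(u_j,\tilde e)$. Therefore
$$H_j(\tilde e\cdot x\mid u_i,\tilde e,[X]_j)\le I(T;u_j\mid u_i,\tilde e,[X]_j)+O(1)\le I(T;u_j\mid[X]_j)+O(1).$$
The last step uses that $\tilde e$ is a function of $(u_i,T)$, and that $u_i$ is a function of $u_j$. By Lemma 8(b), the right side is $o(N)$.

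Lemma 6(b), applied to $U=V\oplus\mathbb R\tilde e$, now gives
$$\tau_{k+1}l\le q'\big(D_j(\omega|\tilde e)-D_i(\omega|\tilde e)\big)+H_j(X)-H_i(X)+o(N).$$
Sum over $s$, and use (3) and Lemma 8(a):
$$\tau_{k+1}Ml\le\Phi_{n+Ml}-\Phi_n+q'H(\tilde e)+o(N)=\tau_kMl+O(l)+o(N).$$
The constant in $O(l)$ does not depend on $M$. For large $M$ this contradicts $\tau_{k+1}>\tau_k$. ∎

### 4.3. The projection determines the pulled-back fibre

Write $N=n+m$. For each value of $T$ choose a point $t\in T\cap V$, and put
$$\Pi=f_{u_n}^{-1}(t+V^\perp).$$
This affine subspace is parallel to $V_n^\perp$ and passes within $O(2^{-m})$ of $x^n$. We identify it with the pair consisting of $V_n$ and the point $\pi_{V_n}\Pi$. It is a function of $\eta=(u_n,T)$. For $a\le m$:

* $[\Pi]_a$ determines $[V_n]_a$.
* $(u_n,[\Pi]_a)$ locates $X$ at level $n+a$.
* $(w_{n,n+a},[V_n]_a)$ locates $\Pi$ at level $a$.

**Proposition 10.** For an extremal sequence, $H_m(\Pi|T)=o(N)$.

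*Proof.* Fix a small $\delta>0$, and put $L=\lfloor\delta N\rfloor$ and $h=\lfloor\delta^2N\rfloor$. For $L\le a\le m-L$, put
$$\xi=(T,[A_n]_L,[\Pi]_a),\qquad w=w_{n,n+a}.$$
We claim that
$$H_{a+L}(\Pi|\xi)\le O(h)+o(N). \tag{10}$$
Granting this, sum over $a=L,2L,\dots$ and use $H([A_n]_L)=O(L)$. We obtain
$$H_m(\Pi|T)\le O(L)+O(h/\delta)+o(N)=O(\delta N)+o(N).$$
Since $\delta$ is arbitrary, the proposition follows. We prove (10) in three steps.

*Step 1: $I(\eta;w|\xi)=o(N)$.* By Lemma 8(b),
$$I(w;T\mid u_n,[X]_{n+a})\le I(u_{n+a};T\mid[X]_{n+a})=o(N).$$
Consequently,
$$H(w|\eta)\ge H(w|u_n,[X]_{n+a})-o(N)\ge H(w|u_n,[\Pi]_a)-o(N).$$
By Lemma 8(c),
$$I(u_n;w\mid[\Pi]_a)\le I(u_n;w,[\Pi]_a\mid[V_n]_a)\le I(u_n;w\mid[V_n]_a)+O(1)=o(N).$$
Thus $H(w|\eta)\ge H(w|[\Pi]_a)-o(N)\ge H(w|\xi)-o(N)$. Since $\xi$ is a function of $\eta$, Step 1 follows.

*Step 2: one continuation reveals one point of $\Pi$.* Let $y$ be the orthogonal projection of $f_w(0)$ onto $\Pi$. Explicitly,
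$$y=f_w(0)-\|A_n\|^{-2}A_n^*\,2^n(b_{n+a}-t),\qquad 2^n|b_{n+a}-t|=O(2^{-a}).$$
So $|y-x^n|=O(2^{-a})$, and $(\xi,w,[b_{n+a}]_{n+a+L})$ locates $y$ at level $a+L$.

Furthermore, $T$ locates $b_{n+a}$ at level $n+a$, and $([A_n]_L,w)$ locates $A_{n+a}=2^ar_wA_nO_w$ at level $L$. Lemma 8(d) therefore gives
$$H_{a+L}(y|\xi,w)\le H_{n+a+L}\big(b_{n+a}\mid[b_{n+a}]_{n+a},[A_{n+a}]_L\big)+O(1)=o(N).$$

*Step 3: several continuations reveal $\Pi$.* Let $J=d-k+1$. Take $J$ copies of $\omega$ that are conditionally independent given $\eta$. Let $w_1,\dots,w_J$ and $y_1,\dots,y_J\in\Pi$ be the corresponding words and points. Conditional independence and Step 1 give
$$I(\eta;w_1,\dots,w_J|\xi)\le\sum_jI(\eta;w_j|\xi)=o(N).$$
Since $\Pi$ is a function of $\eta$, this and Step 2 yield
$$\begin{aligned}H_{a+L}(\Pi|\xi)&\le H_{a+L}(\Pi|\xi,w_1,\dots,w_J)+o(N)\\&\le H_{a+L}\big(\Pi\mid\xi,[y_1]_{a+L},\dots,[y_J]_{a+L}\big)+o(N).\end{aligned} \tag{11}$$

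Let $E$ be the event that each $y_j$, $j\ge2$, has distance at least $2^{-h-1}$ from the affine span of its predecessors. That span is a proper affine subspace of $\Pi$, so it lies in a hyperplane $\{e\cdot y=c\}$ with $e\in V_n^\perp$ a unit vector. Since $2^{-a}=o(2^{-h})$, conditional independence gives
$$\mathbb P(E^c)\le J\,\mathbb E\sup_{e,c}\mathbb P\big(|e\cdot x^n-c|\le2^{-h}\mid\eta\big).$$
This tends to zero by Lemma 9. If $k=d$, then $J=1$ and $E$ always holds.

On $E$, every point of $\Pi$ of bounded norm is an affine combination of the $y_j$ with coefficients of size $2^{O(h)}$. So the cubes $[y_j]_{a+L}$ leave only $2^{O(h)}$ possibilities for $[\Pi]_{a+L}$. Off $E$, the cube $[\Pi]_a$ leaves $2^{O(L)}$ possibilities. Hence the last entropy in (11) is at most $1+O(h)+\mathbb P(E^c)\,O(L)$. This proves (10). ∎

### 4.4. Proof of (8)

Fix $C\in\mathbb N$ and an extremal sequence. After decreasing $N$ by a bounded amount, we may assume $N=n+m$ with $m=Cn$. Put
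$$\zeta=[V_n]_m,\qquad w=w_{nN},\qquad z=f_w(0).$$
By Proposition 10 and the three properties of $\Pi$ listed above,
$$\begin{aligned}H(T)&\ge H(\zeta)+H_m(\Pi|\zeta)+H(T|[\Pi]_m)-o(N)\\&\ge H(\zeta)+H(T|u_n)+H(T|\zeta,w)-o(N).\end{aligned}$$
By Lemma 8(b), $H(T)\le H_n(X)+H(T|u_n)+o(N)$. Since $T$ locates $\pi_Vf_{u_n}(z)$ at level $m$, we conclude that
$$H_n(X)\ge H(\zeta)+H_m(\pi_Vf_{u_n}(z)|\zeta,w)-o(N).$$
By Lemma 8(c), $H(u_n)\le H(\zeta)+H(u_n|\zeta,w)+o(N)$. Therefore
$$\Phi_n+o(N)\ge(1-q')H(\zeta)+\Big[-q'\,\mathbb E\log p_{u_n}-q'H(u_n|\zeta,w)+H_m(\pi_Vf_{u_n}(z)|\zeta,w)\Big].$$

The bracket is an average over the values of $(\zeta,w)$. For each $\zeta$, choose a value $w_\zeta$ that minimizes the quantity being averaged, and put $y_\zeta=f_{w_\zeta}(0)\in B$. Define a random word $u\in\mathcal W_n$ by first sampling $\zeta$, and then sampling $u_n$ given $\zeta$ and $w=w_\zeta$. We still have $\zeta=[O_u^{-1}V]_m$. Hence, by Lemma 6(a),
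$$\Phi_n+o(N)\ge q'\big(-\mathbb E\log p_u-H(u)\big)+H\big(\zeta,[\pi_Vf_u(y_\zeta)]_m\big)\ge\frac{\log Z_k(n,Cn)}{1-q}.$$
Since $\Phi_n=\tau_kn+o(N)$ and $C$ is arbitrary, (8) follows.

### 4.5. Conclusion

Comparing a subspace with a hyperplane inside it gives $\tau_{k-1}\le\tau_k\le\tau_{k-1}+1$. In the definition of $Z_k(n,Cn)$, the point $\pi_Vf_u(y)$ is within $2^{-n}$ of $\pi_Vf_u(0)$. Merging cells increases a sum of $q$th powers, so $\tau_k\le\kappa_k$. These inequalities give "$\le$" in Theorem 1.

For "$\ge$", induct on $k$, the case $k=0$ being trivial. If $\tau_k=\tau_{k-1}+1$, apply the induction hypothesis. Otherwise, let $j\ge k$ be maximal with $\tau_j=\tau_k$. Then $\tau_j<\min(\tau_{j-1}+1,\tau_{j+1})$, and (8) gives $\tau_k=\tau_j\ge\kappa_j$. ∎

## 5. Densities

Words in $\mathcal W_n$ have lengths in an interval $\mathcal L_n=[\,n/\log(1/\min_i r_i),\ O(n)\,]$. Hence, for $\phi\ge0$,
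$$\sum_{u\in\mathcal W_n}p_u\phi(O_u^{-1}V)\le\sum_{l\in\mathcal L_n}P^l\phi(V). \tag{12}$$
Also, for every $\Lambda'<\Lambda(\mathcal O)$,
$$\|P^l\|_{L^2_0(\mathcal O)}\lesssim2^{-\Lambda'n}\qquad(l\in\mathcal L_n). \tag{13}$$

For $1\le q<\infty$, put
$$F_m(W)=2^{-mk(q-1)}\|\pi_W\nu*\psi_m\|_q^q.$$
These functions are uniformly bounded.

**Proposition 11.** Let $\mathcal O$ be an orbit of dimension $\ell$. Suppose that $\int_{\mathcal O}F_m\lesssim2^{-\alpha m}$, that $0\le\beta_0<\alpha$, and that
$$\Lambda(\mathcal O)>\frac{\beta_0}2+\frac{\ell\beta_0}{2(\alpha-\beta_0)}.$$
Then $\beta:=\liminf_m\big(-\frac1m\log\sup_{\mathcal O}F_m\big)$ satisfies $\beta>\beta_0$.

*Proof.* Use $\nu=\sum_{u\in\mathcal W_n}p_uf_u\nu$ and convexity, as in [ARW]. After rescaling by $r_u^{-1}$, the kernel $\psi_{n+m}$ has frequency comparable to $2^m$. It is therefore unchanged by convolution with $\sum_{|j|\le J}\psi_{m+j}$, for a fixed $J$ and all large $m$. Young's inequality gives
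$$F_{n+m}(V)\lesssim\sum_{|j|\le J}\sum_{u\in\mathcal W_n}p_uF_{m+j}(O_u^{-1}V). \tag{14}$$

Fix $\varepsilon>0$, put $\delta=2^{-(1+\varepsilon)m}$, and let $\mathcal A_\delta$ denote averaging over $\delta$-balls in $\mathcal O$. We claim that
$$F_m\lesssim_\varepsilon\mathcal A_\delta F_m+2^{-\alpha m}. \tag{15}$$
Parametrize $\mathcal O$ near $W$ by $y\mapsto g_yW$, where $y\in\mathbb R^\ell$, $g_y\in G$ is smooth in $y$, and $g_0$ is the identity. Put
$$\Psi(y)=2^{-mk(q-1)/q}(\pi_Wg_y^{-1}\nu)*\psi_m\in L^q(W).$$
Then $\|\Psi(y)\|_q^q=F_m(g_yW)$. Differentiating under the integral shows that the derivatives of $\Psi$ of order $M$ have norm $O_M(2^{mM})$. So on $|y|\lesssim\delta$, the function $\Psi$ is within $O_M(2^{-\varepsilon mM})$ of its Taylor polynomial of degree $M-1$.

For a polynomial of bounded degree with values in a Banach space, the norm at the centre of a ball is at most a constant times the average norm on that ball. This follows by integrating against a scalar reproducing kernel. Taking $M$ large proves (15). The constants are uniform in $W$ by homogeneity.

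The operator $P$ commutes with $\mathcal A_\delta$, and $\|\mathcal A_\delta\|_{L^2\to L^\infty}\lesssim\delta^{-\ell/2}$. Thus (13) and (15) give, for $l\in\mathcal L_n$,
$$\sup P^lF_m\lesssim2^{-\alpha m}+\delta^{-\ell/2}2^{-\Lambda'n}\|F_m\|_2 .$$
Suppose $\beta\le\beta_0$. We have $\|F_m\|_2^2\le\sup F_m\int F_m\le2^{-(\alpha+\beta)m+o(m)}$. Use (12) and (14) with $m/(n+m)\to\theta\in(0,1)$, and then let $\varepsilon\to0$. This gives
$$\beta\ge\min\Big(\theta\alpha,\ (1-\theta)\Lambda'+\tfrac\theta2(\alpha+\beta-\ell)\Big).$$
When $\theta>\beta/\alpha$, the second term must be at most $\beta$. Letting $\theta\downarrow\beta/\alpha$ yields
$$\Lambda'\le\frac\beta2+\frac{\ell\beta}{2(\alpha-\beta)}.$$
The right side increases with $\beta$, so this contradicts the hypothesis for $\Lambda'$ close to $\Lambda(\mathcal O)$. ∎

**Proof of Theorem 5.** Take $\alpha=(q-1)S$ and $\beta_0=(q-1)s$ in Proposition 11. Then $\sum_m2^{m(q-1)s}F_m(V)<\infty$, which is the required Besov estimate. ∎

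**Proof of Theorem 2.** Since $\Lambda_k>0$, there are no non-constant invariant functions, so $G$ is transitive on $G_{d,k}$. By Theorem 1,
$$q_*=\sup\{q>1:\tau_k(q)=k\}.$$

*Decay in $L^1$.* We have $\dim_q\nu\to\dim\nu$ as $q\downarrow1$ [SS, Theorem 5.1 and Remark 5.2]. Choose $q_0>1$ and $s$ with $k<s<\dim_{q_0}\nu$. Let $\nu'$ be the restriction of $\nu$ to the cubes of $\mathcal D_m$ of mass at most $2^{-sm}$. The discarded mass is at most $2^{sm(q_0-1)}\sum_Q\nu(Q)^{q_0}$, which is exponentially small in $m$. By Plancherel and polar coordinates,
$$\int\|\pi_W\nu'*\psi_m\|_2^2\,dW\lesssim2^{m(k-d)}\int_{|\xi|\le2^{m+1}}|\widehat{\nu'}|^2\lesssim2^{mk}\sum_{Q\in\mathcal D_m}\nu'(Q)^2\le2^{-(s-k)m}.$$
Use Cauchy–Schwarz on $B(0,2)$ and the decay of $\psi_m$ outside it. This shows that $\int\|\pi_W\nu*\psi_m\|_1\,dW$ decays exponentially. Proposition 11, with $q=1$ and $\beta_0=0$, now gives $c>0$ such that
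$$\sup_V\|\pi_V\nu*\psi_m\|_1\lesssim2^{-cm}. \tag{16}$$
Interpolating with the trivial $L^\infty$ bound $O(2^{km})$ shows that the projections are uniformly bounded in some $L^q$ with $q>1$. By Hölder's inequality, such a bound implies $\tau_k(q)=k$. So $q_*>1$.

*Part 1.* Choose $\tilde q>q$ with $\tau_k(\tilde q)=k$. Uniformly in $V$,
$$\|\pi_V\nu*\psi_m\|_{\tilde q}^{\tilde q}\lesssim2^{mk(\tilde q-1)}\sum_{Q\in\mathcal D_m}\pi_V\nu(Q)^{\tilde q}\le2^{o(m)}.$$
Interpolating with (16) gives uniform exponential decay of $\|\pi_V\nu*\psi_m\|_q$, as required.

*Part 2.* The sets $\{V:\|\pi_V\nu\|_q\le M\}$ are closed, by weak lower semicontinuity of the norm. Suppose that one of them contains a non-empty open set $\mathcal U$. Since $\pi_V\nu\ge p_u\pi_Vf_u\nu$, the norm is also bounded on each $O_u^{-1}\mathcal U$. The semigroup $\{O_u^{-1}\}$ is dense in the compact group $G$, so finitely many of these sets cover $G_{d,k}$. Hence the densities $g_V$ of $\pi_V\nu$ are uniformly bounded in $L^q$.

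Let $B'\subset V$ be a ball of radius $\rho\le1$, and choose $n$ with $\rho/4<2^{-n}\le\rho/2$. Each measure $\pi_Vf_u\nu$, $u\in\mathcal W_n$, has $L^q$ norm $O(\rho^{-k/q'})$. Those that charge $B'$ are supported in $2B'$. The triangle inequality gives
$$\Big(\frac1{|B'|}\int_{B'}g_V^q\Big)^{1/q}\lesssim\frac1{|2B'|}\int_{2B'}g_V .$$
Gehring's lemma [Gi, Chapter V, Proposition 1.1] states that such a reverse Hölder inequality implies a local $L^{\tilde q}$ bound for some $\tilde q>q$. The exponent and the bound depend only on $k$, $q$, the implied constant and the $L^q$ norm. So the $g_V$ are uniformly bounded in $L^{\tilde q}$. Thus $\tau_k(\tilde q)=k$, and $q<q_*$.

For $q\ge q_*$, all the closed sets above are therefore nowhere dense. Baire's theorem finishes the proof. ∎

## 6. Proofs of the corollaries

Merging the cubes $Q$ in the definition of $Z_j$ gives
$$Z_j(n,m)\le\sup_{U\in G_{d,j}}\sum_{Q'\in\mathcal D_m}\mathsf p\{u\in\mathcal W_n:O_u^{-1}U\in Q'\}^q. \tag{17}$$
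Also $\kappa_d\ge\tau_d=\dim_q\nu$.

We use two standard properties of the Rényi entropy $\frac1{1-q}\log\sum_i a_i^q$ of a probability vector. It is non-increasing in $q$, and its quotient by $q'$ is non-decreasing in $q$. In particular, the inequality $\dim_q\nu>k$ persists when $q$ is increased slightly.

### Proof of Corollary 3

Let $1\le j<d$ and $U\in G_{d,j}$. The $k$-planes that contain $U$ or are contained in $U$ form a compact submanifold of $G_{d,k}$ of positive codimension. Let $\phi_U$ be the indicator of its $C_02^{-Cn}$-neighbourhood, where $C_0$ is a large constant. The integral $v=\int\phi_U$ does not depend on $U$, and $v=O(2^{-Cn})$.

If $U$ and $U'$ lie in the same cube of $\mathcal D_{Cn}$, then $\langle\phi_U,\phi_{U'}\rangle\gtrsim v$. Moreover, $\phi_{O_u^{-1}U}=\phi_U\circ O_u$. By positivity and (13), for $\Lambda'<\Lambda_k$,
$$v\sum_{Q'}\mathsf p\{O_u^{-1}U\in Q'\}^2\lesssim\Big\|\sum_{l\in\mathcal L_n}(P^l)^*\phi_U\Big\|_2^2\lesssim n^2\big(v^2+2^{-2\Lambda'n}v\big).$$
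Take $C>2\Lambda'$. Then (17) and the two monotonicity properties give
$$\kappa_j(q)\ge\min(2,q')\,\Lambda_k\qquad(1\le j<d).$$
The hypotheses of the corollary persist for some $\tilde q>q$, and they imply $\dim\nu>k$. So $\kappa_j(\tilde q)\ge k$ for all $j\ge1$. Hence $q<q_*$, and Theorem 2 applies.

*Sharpness.* Take $a<k/q'$ arbitrarily close to $k/q'$, so that $q'a+d-k>k$. For small $r$, choose $3r$-separated centres in $B(0,1/2)$ of two types: $M_0\asymp r^{-(d-k)}$ centres in $V^\perp$, and $M_1\asymp r^{-d}$ further centres.

Let $\mu$ be a finitely supported probability on $SO(d)$ whose averaging operator has norm at most $r^a$ on $L^2_0$. A high convolution power of a measure with a spectral gap will do [BG, BdS]; for $d=4$, use a product measure on $SU(2)\times SU(2)$. Define the system as follows.

* At a centre $t$ of the first type, use the map $rx+t$ with weight $r^a/M_0$.
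* At a centre $t$ of the second type, use the maps $rOx+t$ with weights $(1-r^a)\mu(O)/M_1$.

Then $\|P\|_{L^2_0}\le2r^a$, so $\Lambda_k\ge a-o(1)$ as $r\to0$.

Let $P_t$ be the total weight at the centre $t$, and let $\varphi_\delta$ be a compactly supported radial mollifier at scale $\delta$. The balls $B(t,r)$ are separated. So the triangle inequality within each ball gives, for small $\delta$,
$$\|\nu*\varphi_\delta\|_q^q\le r^{-d(q-1)}\Big(\sum_tP_t^q\Big)\|\nu*\varphi_{\delta/r}\|_q^q.$$
Iterating, we get
$$\dim_q\nu\ge\frac{\log\sum_tP_t^q}{(q-1)\log r}=\min(q'a+d-k,\ d)-o(1)>k.$$
However, words of the first type give $\pi_V\nu(\overline B(0,r^n))\ge r^{an}$. An $L^q$ density would give the upper bound $O(r^{nk/q'})$. Hence $\pi_V\nu\notin L^q$. ∎

### Proof of Corollary 4

We claim that, for large $C$ and $j\in\{1,2\}$, each set of words in (17) with $m=Cn$ has at most $n^{O(1)}$ elements.

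Let $e$ be a unit vector spanning $U$ or $U^\perp$. The set splits into two classes, in each of which the vectors $O_u^{-1}e$ agree up to $O(2^{-Cn})$. Fix a word $v$ in one class, and put $h_u=O_uO_v^{-1}$ for $u$ in that class. These rotations are distinct. Each is within $O(2^{-Cn})$ of a rotation about $e$, so
$$h_uh_{u'}-h_{u'}h_u=O(2^{-Cn}).$$
The entries of this matrix lie in a fixed number field $\mathbb F$ and have logarithmic height $O(n)$. By Liouville's inequality they vanish when $C$ and $n$ are large. So the $h_u$ commute.

An abelian subgroup of $SO(3)$ is a Klein four-group or has a common axis. In the second case, the $h_u$ have a common isotropic eigenvector over an extension $\mathbb F'/\mathbb F$ of degree at most 2, and the eigenvalue $z_u$ determines $h_u$. It satisfies
$$z_u^2-(\operatorname{tr}h_u-1)z_u+1=0.$$
Thus $z_u$ is an $S$-unit of height $O(n)$, where $S$ consists of the places of $\mathbb F'$ above a fixed finite set of places of $\mathbb F$. The group of $S$-units has bounded rank, and height is a norm on it modulo torsion. By Northcott's theorem, only boundedly many elements have height at most 1, uniformly in $\mathbb F'$. A volume packing argument now leaves $n^{O(1)}$ possibilities for $z_u$. This proves the claim.

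It follows that
$$Z_j(n,Cn)\le n^{O(1)}\sum_{u\in\mathcal W_n}p_u^q\lesssim n^{O(1)}\sum_{Q\in\mathcal D_n}\nu(Q)^q .$$
So $\kappa_j\ge\dim_q\nu$ for all $j\ge1$. Theorem 1 gives $\tau_k(q)=\min(k,\dim_q\nu)$, which proves part 1.

Proper closed subgroups of $SO(3)$ are virtually abelian, so they contain no free semigroup on two generators. Hence $G=SO(3)$. By the Bourgain–Gamburd theorem, finitely many algebraic rotations generating a dense subgroup have a spectral gap ([BG]; see [LV, Theorem A]). So $\Lambda_k>0$, and Theorem 2 applies when $\dim\nu>k$.

If $\dim_q\nu>k$, then $q<q_*$. Conversely, suppose $q<q_*$. Then $\dim_{\tilde q}\nu\ge k$ for some $\tilde q>q$, while $\dim_{q_0}\nu>k$ for some $q_0\in(1,q)$. Concavity of $q\mapsto(q-1)\dim_q\nu$ gives $\dim_q\nu>k$. This proves part 2.

For part 3 we argue as in [Sh]. Let $s=\dim K$, and let $\nu$ be the natural self-similar measure, which is Ahlfors $s$-regular. Then $\tau_k(q)=\min(k,s)$ for all $q$. Letting $q\to\infty$ shows that the $\delta$-neighbourhood of any affine subspace of codimension $k$ has mass at most $\delta^{\min(k,s)-o(1)}$. Each $\delta$-ball centred in $K$ has mass $\gtrsim\delta^s$. So a $\delta$-separated subset of the slice has at most $\delta^{-\max(s-k,0)-o(1)}$ points. ∎

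## References

[ARW] A. Algom, F. Rodriguez Hertz, Z. Wang, *Smooth projections of self-similar measures*, arXiv:2607.15635.

[ARW2] A. Algom, F. Rodriguez Hertz, Z. Wang, *Absolutely continuous convolutions and projections of fractal measures*, arXiv:2609.36035.

[BdS] Y. Benoist, N. de Saxcé, *A spectral gap theorem in simple Lie groups*, Invent. Math. 205 (2016).

[BG] J. Bourgain, A. Gamburd, *On the spectral gap for finitely-generated subgroups of SU(2)*, Invent. Math. 171 (2008).

[BHR] B. Bárány, M. Hochman, A. Rapaport, *Hausdorff dimension of planar self-affine sets and measures*, Invent. Math. 216 (2019).

[CS] E. Corso, P. Shmerkin, *Dynamical self-similarity, $L^q$-dimensions and Furstenberg slicing in $\mathbb R^d$*, preprint, 2024.

[Gi] M. Giaquinta, *Multiple Integrals in the Calculus of Variations and Nonlinear Elliptic Systems*, Princeton University Press, 1983.

[Ho] M. Hochman, *On self-similar sets with overlaps and inverse theorems for entropy in $\mathbb R^d$*, arXiv:1503.09043.

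[JS] X. Jin, T. Sahlsten, *Absolute continuity of projections and dimension conservation for self-similar sets and measures*, arXiv:2609.29301.

[JS2] X. Jin, T. Sahlsten, *Diophantine conditions for absolute continuity of projections for self-similar measures*, arXiv:2611.12607.

[KK] S. Kittle, C. Kogler, *On $L^p$ density of self-similar measures and Bernoulli convolutions*, arXiv:2611.17277.

[LPS] A. Lubotzky, R. Phillips, P. Sarnak, *Hecke operators and distributing points on the sphere I*, Comm. Pure Appl. Math. 39 (1986).

[LV] E. Lindenstrauss, P. Varjú, *Random walks in the group of Euclidean isometries and self-similar measures*, Duke Math. J. 165 (2016).

[Sh] P. Shmerkin, *On Furstenberg's intersection conjecture, self-similar measures, and the $L^q$ norms of convolutions*, Ann. of Math. 189 (2019).

[SS] P. Shmerkin, B. Solomyak, *Absolute continuity of self-similar measures, their projections and convolutions*, Trans. Amer. Math. Soc. 368 (2016).

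[SU] P. Shmerkin, S. Usuki, *Markov-driven self-similar measures and non-homogeneous slicing*, arXiv:2611.00962.

[Us] S. Usuki, *On the $L^q$ dimension of stationary measures for Möbius iterated function systems*, arXiv:2501.13729.
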